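\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title{Ulam stability of linear groups over commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ulam stability, universal lattices, congruence subgroups, bounded reduction, polynomial rings}
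\subjclass[2020]{20H25 (primary), 19B14, 39B82 (secondary)}

\begin{document}

\begin{abstract}
We prove that for $n\ge 3$ the group $\SL(n,R)$ is Ulam stable for every commutative ring $R$: a uniform almost representation by unitary matrices is uniformly close to a representation. The estimate is linear and depends neither on the ring nor on the dimension. The same holds for all congruence subgroups, including those of infinite index. For rings of $S$-integers, stability is a theorem of Burger, Ozawa and Thom, which rests on bounded generation. We replace bounded generation by a bound on the elementary length of the powers of a matrix, valid over every commutative ring.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is Ulam's stability problem for linear groups over commutative rings. We solve it for matrices of size at least three.

Let $\|\cdot\|$ be a unitarily invariant submultiplicative norm on complex $d\times d$ matrices, such as the operator norm or a Schatten norm. An {\it $\eps$-representation} of a group $\Gamma$ is a map $\mu\colon\Gamma\to U(d)$ such that $\mu(1)=1$ and
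$$
\|\mu(gh)-\mu(g)\mu(h)\|\le\eps\qquad\text{for all } g,h\in\Gamma.
$$
The group is called {\it Ulam stable} if, in the operator norm, every $\eps$-representation is uniformly within $\delta(\eps)$ of a representation, where $\delta(\eps)$ is independent of $d$ and tends to zero with $\eps$.

Kazhdan \cite{Kazhdan} showed that amenable groups are Ulam stable and that surface groups of genus at least two are not. Burger, Ozawa and Thom \cite{BOT} proved stability of $\SL(n,R)$ for $n\ge 3$ when $R$ is a localisation of the ring of integers of a number field. Glebsky, Lubotzky, Monod and Rangarajan \cite{GLMR} proved it, for all the norms above, for lattices in many semisimple groups of higher rank. Their method was applied to lamplighters and Thompson groups in \cite{FFR}.

Neither approach reaches general rings. The theorem of \cite{GLMR} needs an ambient locally compact group. The proof in \cite{BOT} needs bounded generation of congruence subgroups, see \cite{CarterKeller}, \cite{Morris}. Bounded elementary generation is false for $\SL(n,\CC[x])$ by a theorem of van der Kallen \cite{vdK}, and it is an open problem for Shalom's {\it universal lattices} $\SL(n,\Z[x_1,\ldots,x_k])$, see \cite{Shalom}. Universal lattices do have property (T) and several stronger properties, see \cite{ShalomICM}, \cite{VasBounded}, \cite{MimuraTT}. As far as we know, however, their Ulam stability was open for all $n\ge3$ and $k\ge 1$.

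We show that no condition on the ring is needed. Below $t_{ij}(a)$ denotes an elementary transvection.

\begin{thm}\label{main}
For every $n\ge 3$ there is $\eps_n>0$ with the following property. Let $R$ be a commutative ring and $J$ an ideal of $R$. Let $\Gamma\le\GL(n,R)$ be a subgroup that contains all $t_{ij}(a)$ with $a\in J$ and has amenable image in $\GL(n,R/J)$. Then for every $\eps$-representation $\mu\colon\Gamma\to U(d)$ with $\eps\le\eps_n$ there is a homomorphism $\pi\colon\Gamma\to U(d)$ such that
$$
\|\mu(g)-\pi(g)\|\le 11\eps\qquad\text{for all } g\in\Gamma.
$$
\end{thm}

The number $\eps_n$ does not depend on $R$, $J$, $\Gamma$, $d$ or the norm.

\begin{cor}\label{normal}
Let $R$ be a commutative ring and $n\ge 3$. Every subgroup of $\GL(n,R)$ normalised by the elementary group $E(n,R)$ is Ulam stable, and so are its subgroups of finite index. This applies to $\GL(n,R)$, $\SL(n,R)$, $E(n,R)$ and all principal congruence subgroups, and in particular to the universal lattices.
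\end{cor}

By \cite{BOT}, the corollary fails for $\SL(2,\Z)$. By the same paper, $U(d)$ cannot be replaced by the unitary group of an infinite-dimensional space once $\Gamma$ contains a non-abelian free subgroup.

Our substitute for bounded generation is the following algebraic statement.

\begin{thm}\label{powers}
For every $n\ge 3$ there is a number $L$ such that for any commutative ring $R$, any $g\in\SL(n,R)$, $a\in R$, $i\ne j$ and $m\ge 1$, the matrix
$$
\bigl(g\,t_{ij}(a)\bigr)^m g^{-m}
$$
is a product of $L$ elementary transvections. It is also a product of $L$ matrices conjugate in $E(n,R)$ to elementary transvections with parameters in $aR$.

In particular, if $g$ is a product of $N$ elementary transvections, then every power of $g$ is a product of $LN$ elementary transvections.
\end{thm}

The point is that $L$ is independent of $m$. Bounds on the length of a single commutator, see \cite{SivStep}, \cite{Stepanov}, give only an estimate that grows with $m$. For a Euclidean ring and $n\ge 6$, Mimura \cite{MimuraEuclid} proved that the commutator length of $g^m$ grows sublinearly; Theorem~\ref{powers} shows that it is bounded. Powers of $2\times 2$ matrices were handled in a bounded number of steps in \cite{CarterKeller} by means of Mennicke symbols. We do not compute $L$ or $\eps_n$.

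The method comes from bounded reduction over polynomial rings, due to Vaserstein \cite{VasBounded} for the special linear group and to Gvozdevsky \cite{Gvozd} for orthogonal groups. Its key idea is an effective form of Quillen--Suslin patching: the shift $y\mapsto y+s^kz$ of a variable costs a number of transvections that does not depend on $k$, and a bounded number of such shifts removes the variable. We apply this idea to all powers of a matrix at once. What we add is the local input, which consists of a monic inversion principle for sequences of unbounded degree and a transposition argument for companion matrices. The passage to Theorem~\ref{main} follows the plan of \cite{BOT}, with an induction on word length in place of bounded generation.

Section~\ref{prelim} fixes the notation and collects known results. In Section~\ref{sequences} we study bounded sequences of matrices. In Section~\ref{reduction} the three statements above are derived from two propositions, which are proved in Sections~\ref{powersection} and~\ref{levelsection}.

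\section{Preliminaries and notation}\label{prelim}

\subsection*{Rings and matrices}

All rings are commutative and unital, all groups are discrete, and $n\ge 3$. We write $R_s$ for $R[s^{-1}]$ and $\langle a_1,\ldots,a_k\rangle$ for the ideal generated by $a_1,\ldots,a_k$. The unit ideal has infinite height. The standard basis of $R^n$ is $e_1,\ldots,e_n$, and $g^t$ is the transpose of $g$. The group $\SL(2,R)$ is embedded in $\SL(n,R)$ as the upper left block.

By a {\it transvection} we always mean a matrix $t_{ij}(a)=1+ae_{ij}$ with $i\ne j$, and we call $a$ its parameter. Transvections generate $E(n,R)$. The set of products of at most $N$ of them is $E(n,R)^{\le N}$.

For an ideal $I$, the group $E(n,I)$ is generated by the transvections with parameters in $I$. Its normal closure in $E(n,R)$ is $E(n,R,I)$. The kernel of $\GL(n,R)\to\GL(n,R/I)$ is $\GL(n,R,I)$.

\subsection*{Structure of the general linear group}

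We use the following classical facts. For (a) and (g) see \cite{Suslin} and \cite{VasNormal}; for (b) see \cite{Tits}. Parts (c), (d) and (e) are due to Suslin, see \cite{Suslin} and Chapters III and VI of \cite{Lam}. Part (f) follows from Bak's nilpotency theorem \cite{Bak}.

\begin{lem}\label{known}
Let $I$ be an ideal of a ring $R$, and let $P=\Z[x_1,\ldots,x_k]$.
\begin{itemize}
\item[(a)] $E(n,R,I)$ is normal in $\GL(n,R)$, and $[E(n,R),\GL(n,R,I)]\le E(n,R,I)$.
\item[(b)] $E(n,R,I^2)\le E(n,I)$.
\item[(c)] $\SL(n,P)=E(n,P)$.
\item[(d)] If $s\in R[y]$ is monic, then $\GL(n,R[y])\cap E(n,R[y]_s)=E(n,R[y])$.
\item[(e)] If $k\ge 1$, then an ideal of $P$ of height at least $2$ contains, after an invertible change of variables, a polynomial monic in the last variable.
\item[(f)] If $R$ is finitely generated, then $\GL(n,R)/E(n,R)$ is solvable.
\item[(g)] If $\Gamma\le\GL(n,R)$ is normalised by $E(n,R)$, then for some ideal $J$ the group $\Gamma$ contains $E(n,R,J)$ and consists of matrices that are scalar modulo $J$.
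\end{itemize}
\end{lem}

\begin{lem}\label{amenable}
Suppose that $\Gamma\le\GL(n,R)$ has amenable image in $\GL(n,R/J)$. Let $J_0\subseteq J$ be an ideal of $R$ of finite index in $J$, and let $I$ be a power of $J_0$. Then the image of $\Gamma$ in $\GL(n,R)/E(n,R,I)$ is amenable.
\end{lem}

\begin{proof}
Consider the normal series
$$
\GL(n,R,J)\ge\GL(n,R,J_0)\ge\GL(n,R,I)\ge\GL(n,R,I)\cap E(n,R)\ge E(n,R,I).
$$
The first factor is finite and the second is nilpotent. The third embeds into $\GL(n,R)/E(n,R)$, which is locally solvable by Lemma~\ref{known}(f). The fourth is abelian by Lemma~\ref{known}(a). Amenability passes to subgroups and extensions, and the claim follows.
\end{proof}

\subsection*{Almost representations}

A unitarily invariant submultiplicative norm dominates the operator norm. It satisfies $\|X^*\|=\|X\|$ and $\|XYZ\|\le\|X\|_{\op}\|Y\|\|Z\|_{\op}$. Given an $\eps$-representation $\mu$, we put $\ell(g)=\|\mu(g)-1\|$. Then
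\begin{equation}\label{subadd}
\ell(gh)\le\ell(g)+\ell(h)+\eps.
\end{equation}

\begin{lem}\label{nss}
If $\ell(g^m)\le 1$ for all $m\ge 1$, then $\ell(g^m)\le 2\eps$ for all $m\ge 1$.
\end{lem}

\begin{proof}
If $V$ is unitary and $\|V-1\|\le 1$, then $\|(V+1)^{-1}\|_{\op}\le 1/\sqrt3$, so $\sqrt3\,\|V-1\|\le\|V^2-1\|$. Taking $V=\mu(g^m)$, we get $\sqrt3\,\ell(g^m)\le\ell(g^{2m})+\eps$. Hence $\lambda=\sup_m\ell(g^m)$ satisfies $(\sqrt3-1)\lambda\le\eps$.
\end{proof}

The next lemma is Kazhdan's theorem \cite{Kazhdan}. We recall the proof given in \cite{BOT}, to make clear that it works for all our norms.

\begin{lem}\label{kazhdan}
An $\eps$-representation $\mu$ of an amenable group with $\eps\le 1/20$ is uniformly within $2\eps$ of a unitary representation.
\end{lem}

\begin{proof}
Write a right invariant mean as $\int dx$. Put $\mu'(g)=\int\mu(x)^*\mu(xg)\,dx$ and $\Delta_g(x)=\mu(xg)-\mu(x)\mu(g)$. Then $\mu'(1)=1$, $\mu'(g)^*=\mu'(g^{-1})$, $\|\mu'(g)\|_{\op}\le1$ and $\|\mu'(g)-\mu(g)\|\le\eps$. Moreover,
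$$
\mu'(g^{-1}h)-\mu'(g)^*\mu'(h)=\int\Delta_g(x)^*\Delta_h(x)\,dx-\bigl(\mu'(g)-\mu(g)\bigr)^*\bigl(\mu'(h)-\mu(h)\bigr),
$$
and this has norm at most $2\eps^2$. The case $h=g$ shows that $\mu'(g)$ is within $2\eps^2$ of the unitary factor $\mu_1(g)$ of its polar decomposition. So $\mu_1$ is an $8\eps^2$-representation within $\eps+2\eps^2\le 1.1\eps$ of $\mu$. Since $8\eps^2\le 0.4\eps$, the iterates of this construction converge to a representation within $1.1\eps/0.6\le2\eps$ of $\mu$.
\end{proof}

\section{Bounded sequences of matrices}\label{sequences}

\begin{defn}
A sequence in $\GL(n,R)$ is {\it bounded over $R$} if all its terms lie in $E(n,R)^{\le N}$ for one $N$.
\end{defn}

Let $\tilde R=R^{\N}$ be the ring of all sequences in $R$. It contains $R$ as the constant sequences. A sequence in $\GL(n,R)$ is the same as an element of $\GL(n,\tilde R)$. As in \cite{vdK}, it is bounded if and only if it belongs to $E(n,\tilde R)$. Indeed, by inserting trivial factors one can write all products of $N$ transvections with one fixed list of positions $(i,j)$.

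The first two lemmas are the shift of a variable from \cite{VasBounded} and Section~6 of \cite{Gvozd}, in a form that applies to matrices as well as to columns. The use of a universal ring to obtain bounds is borrowed from \cite{Stepanov}.

\begin{lem}\label{shift}
For every $N$ there is a number $\varphi_n(N)$ with the following property. Let $s$ be a non-zero-divisor of a ring $R$, and let $g(z)\in E(n,R_s[z])^{\le N}$ satisfy $g(0)=1$. Then $g(s^kz)\in E(n,R[z])^{\le\varphi_n(N)}$ for all large $k$.
\end{lem}

\begin{proof}
Write
$$
g(z)=\prod_{\nu=1}^N t_{i_\nu j_\nu}\Bigl(\frac{a_\nu+zb_\nu(z)}{s^l}\Bigr),\qquad a_\nu\in R,\quad b_\nu\in R[z].
$$
Let $\Lambda=\Z[\sigma,\alpha_1,\ldots,\alpha_N,\beta_1,\ldots,\beta_N]$, and define matrices over $\Lambda_\sigma[\zeta]$ by
$$
p(\zeta)=\prod_{\nu=1}^N t_{i_\nu j_\nu}\Bigl(\frac{\alpha_\nu+\zeta\beta_\nu}{\sigma}\Bigr),\qquad w(\zeta)=p(\zeta)p(0)^{-1}.
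$$
Since $w(0)=1$, the matrix $w(\sigma^q\zeta)$ lies in $\SL(n,\Lambda[\zeta])$ for some $q$. By Lemma~\ref{known}(c) it is a product of transvections over $\Lambda[\zeta]$. There are only finitely many lists $(i_\nu,j_\nu)$, so the number of factors is bounded by some $\varphi_n(N)$.

The homomorphism $\Lambda[\zeta]\to R[z]$ given by
$$
\sigma\mapsto s^l,\qquad\alpha_\nu\mapsto a_\nu,\qquad\beta_\nu\mapsto b_\nu(s^{lq}z),\qquad\zeta\mapsto z
$$
takes $w(\sigma^q\zeta)$ to $g(s^{lq}z)g(0)^{-1}=g(s^{lq}z)$. For $k>lq$, substitute $s^{k-lq}z$ for $z$.
\end{proof}

\begin{lem}\label{patch}
Let $B$ be a domain, and let $s_1,\ldots,s_\delta\in B$ be non-zero elements generating the unit ideal. Let $b(y)$ be a matrix over $B[y]$ with $n$ rows and any number of columns. If $b(y)\in E(n,B_{s_i}[y])^{\le N}b(0)$ for every $i$, then
$$
b(y)\in E(n,B[y])^{\le\delta\varphi_n(2N)}\,b(0).
$$
\end{lem}

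\begin{proof}
Let $b(y)=g_i(y)b(0)$ with $g_i\in E(n,B_{s_i}[y])^{\le N}$. Then $b(y+z)=g_i(y+z)g_i(y)^{-1}b(y)$. Lemma~\ref{shift} for $R=B[y]$ gives $k$ such that
$$
b(y+s_i^kz)\in E(n,B[y,z])^{\le\varphi_n(2N)}\,b(y),\qquad i=1,\ldots,\delta.
$$
Choose $c_i\in B$ with $\sum c_is_i^k=1$, and put $y_i=(c_1s_1^k+\ldots+c_is_i^k)y$. The substitution $y\mapsto y_{i-1}$, $z\mapsto c_iy$ shows that $b(y_i)\in E(n,B[y])^{\le\varphi_n(2N)}b(y_{i-1})$. Since $y_0=0$ and $y_\delta=y$, we are done.
\end{proof}

The third lemma extends Lemma~\ref{known}(d) to sequences. It is not a special case of that result, because a sequence of polynomials may have unbounded degree. The factorisation in the proof is the usual one for analytic isomorphisms, see \cite{Vorst}.

\begin{lem}\label{monic}
Let $B$ be a ring, $A=B[y]$, and let $s\in A$ be monic. Then
$$
\GL(n,\tilde A)\cap E\bigl(n,(\tilde A)_s\bigr)=E(n,\tilde A).
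$$
\end{lem}

\begin{proof}
The sequences of bounded degree form a subring $A'=\tilde B[y]$ of $\tilde A$. The element $s$ is monic in $A'$ and is a non-zero-divisor in $\tilde A$. Termwise division with remainder by powers of $s$, and comparison of degrees, give
\begin{equation}\label{division}
(\tilde A)_s=s^k\tilde A+A'_s\quad\text{for all } k,\qquad\qquad\tilde A\cap A'_s=A'.
\end{equation}

We claim that $E(n,(\tilde A)_s)=E(n,\tilde A)\,E(n,A'_s)$. It suffices to check that the right-hand side is stable under right multiplication by $t_{ij}(a)$ for $a\in(\tilde A)_s$. Let $v\in E(n,A'_s)$. Lemma~\ref{shift}, applied to $R=\tilde A$ and $vt_{ij}(z)v^{-1}$, gives $k$ such that $vt_{ij}(s^kb)v^{-1}\in E(n,\tilde A)$ for all $b\in\tilde A$. By \eqref{division} we can write $a=s^kb+a'$ with $b\in\tilde A$ and $a'\in A'_s$. Then
$$
v\,t_{ij}(a)=\bigl(vt_{ij}(s^kb)v^{-1}\bigr)\cdot\bigl(v\,t_{ij}(a')\bigr),
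$$
which proves the claim.

Now let $u\in\GL(n,\tilde A)$ be elementary over $(\tilde A)_s$. Write $u=wv$ with $w\in E(n,\tilde A)$ and $v\in E(n,A'_s)$. The entries of $v=w^{-1}u$ and of its inverse lie in $\tilde A\cap A'_s=A'$. By Lemma~\ref{known}(d) for the ring $\tilde B$, we get $v\in E(n,A')$. Thus $u\in E(n,\tilde A)$.
\end{proof}

\section{Reduction of the theorems to Propositions \ref{cyclic} and \ref{level}}\label{reduction}

The first proposition concerns a single matrix and claims no uniformity.

\begin{prop}\label{cyclic}
For any ring $B$ and any $g\in E(n,B)$, the sequence $(g^m)_{m\ge1}$ is bounded over $B$.
\end{prop}

\begin{prop}\label{level}
Let $J$ be an ideal of $R$, and let $\mu$ be an $\eps$-representation of $E(n,J)$ with $0\le\eps\le 1/20$. Then there is an ideal $J_0\subseteq J$ of $R$, of finite index in $J$, such that $\ell(t_{ij}(a))\le 2\eps$ for all $i\ne j$ and all $a\in J_0^2$.
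\end{prop}

Assuming both, we prove the statements of the introduction.

\subsection*{Proof of Theorem \ref{powers}}

Let $B=\Z[x_{11},\ldots,x_{nn}]/\langle\det-1\rangle$, which is a domain, and let $x\in\SL(n,B)$ be the generic matrix. Over a local ring every matrix of determinant one is elementary. Hence there are non-zero $s_1,\ldots,s_\delta\in B$ that generate the unit ideal and satisfy $x\in E(n,B_{s_k})$ for all $k$. Put
$$
b_m(y)=\bigl(x\,t_{ij}(y)\bigr)^m.
$$
By Proposition~\ref{cyclic}, the sequences $(b_m(y))_m$ and $(b_m(0))_m$ are bounded over each ring $B_{s_k}[y]$. So the hypothesis of Lemma~\ref{patch} holds for all $b_m$ with the same $N$. We obtain $L$, independent of $m$, $i$ and $j$, such that
$$
\bigl(x\,t_{ij}(y)\bigr)^mx^{-m}=\prod_{\nu=1}^L t_{i_\nu j_\nu}(a_\nu+yf_\nu),\qquad a_\nu\in B,\quad f_\nu\in B[y].
$$
Let $h_\nu=t_{i_1j_1}(a_1)\cdots t_{i_\nu j_\nu}(a_\nu)$. Setting $y=0$ shows that $h_L=1$. Therefore the same matrix equals
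$$
\prod_{\nu=1}^L h_\nu\,t_{i_\nu j_\nu}(yf_\nu)\,h_\nu^{-1}.
$$
The homomorphism $B[y]\to R$ with $x\mapsto g$ and $y\mapsto a$ gives both factorisations. The last assertion of the theorem follows by induction on $N$, and by taking inverses for negative powers. \qed

\subsection*{Proof of Theorem \ref{main}}

We first fix the constant. With $B$ and $x$ as above, consider the ideal $\mathfrak a=\langle y_1,y_2\rangle$ of $B[y_1,y_2]$. By Lemma~\ref{known}(a),(b), each matrix $x\,t_{ij}(y_1y_2)\,x^{-1}$ is a product of transvections with parameters in $\mathfrak a$. Let $L'$ bound the number of factors for all $i\ne j$, and set
$$
\eps_n=\min\Bigl(\frac1{80},\ \frac1{3LL'+2}\Bigr).
$$

Let $\mu$ be an $\eps$-representation of $\Gamma$ with $\eps\le\eps_n$. Take $J_0$ from Proposition~\ref{level}, and put $K=J_0^2$ and $H=E(n,R,K^2)$. By Lemma~\ref{known}(a),(b) we have $H\le E(n,K)\le\Gamma$, and $H$ is normal in $\Gamma$. The group $H$ is generated by the symmetric set
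$$
Z=\{h\,t_{ij}(ab)\,h^{-1}\colon h\in E(n,R),\ a,b\in K,\ i\ne j\}.
$$

\smallskip

{\bf Step 1.} Show that $\ell((gz)^m)\le\ell(g^m)+3LL'\eps$ for all $g\in H$, $z\in Z$ and $m\ge1$.

\smallskip

Let $z=ht_{ij}(ab)h^{-1}$. Apply Theorem~\ref{powers} to $h^{-1}gh$ and $t_{ij}(ab)$, and conjugate the result by $h$. Every element of $abR$ is again a product of two elements of $K$, so $(gz)^mg^{-m}$ is a product of $L$ elements of $Z$. By specialisation from $B[y_1,y_2]$, every element of $Z$ is a product of at most $L'$ transvections with parameters in $K$. Each of these transvections has $\ell\le2\eps$, and \eqref{subadd} gives the inequality.

\smallskip

{\bf Step 2.} Show that $\ell\le2\eps$ on $H$.

\smallskip

Let $X$ be the set of all $g\in H$ such that $\ell(g^m)\le2\eps$ for every $m\ge1$. It contains $1$. If $g\in X$ and $z\in Z$, then Step 1 gives
$$
\ell((gz)^m)\le(3LL'+2)\eps\le1\qquad\text{for all } m\ge1.
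$$
By Lemma~\ref{nss} we get $gz\in X$. Hence $X=H$.

\smallskip

{\bf Step 3.} Pass to the quotient $\Gamma/H$.

\smallskip

By Step 2, the values of $\mu$ at two elements of the same coset of $H$ differ by at most $3\eps$. Choose a set-theoretic section $\sigma\colon\Gamma/H\to\Gamma$ with $\sigma(1)=1$. Then $\mu\circ\sigma$ is a $4\eps$-representation of $\Gamma/H$, and $4\eps\le1/20$. The group $\Gamma/H$ is amenable by Lemma~\ref{amenable} with $I=J_0^4$. By Lemma~\ref{kazhdan}, there is a unitary representation of $\Gamma/H$ within $8\eps$ of $\mu\circ\sigma$. Its pullback to $\Gamma$ is within $11\eps$ of $\mu$. \qed

\subsection*{Proof of Corollary \ref{normal}}

A group $\Gamma$ normalised by $E(n,R)$ satisfies the hypothesis of Theorem~\ref{main} with the ideal $J$ from Lemma~\ref{known}(g). Let $\Gamma_1\le\Gamma$ have finite index. Apply Proposition~\ref{level} with $\eps=0$ to the permutation representation on $\Gamma/\Gamma_1$. This shows that $E(n,J_0^2)\le\Gamma_1$. The image of $\Gamma_1$ in $\GL(n,R/J_0^2)$ is amenable by Lemma~\ref{amenable}. So Theorem~\ref{main} applies to $\Gamma_1$ too. \qed

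\section{Bounding the powers of a matrix}\label{powersection}

Here we prove Proposition~\ref{cyclic}. We treat companion matrices first. Then we put a given matrix into a family that is conjugate to a companion matrix after a monic polynomial is inverted.

We start from Vaserstein's bounded reduction theorem \cite{VasBounded}. Since that paper is a preprint, we include a proof, along the lines of \cite{VasBounded} and \cite{Gvozd}.

\begin{lem}\label{reduce}
Let $P=\Z[x_1,\ldots,x_k]$. Then $\SL(n,P)=E(n,P)^{\le N}\SL(2,P)$ for some $N$ depending only on $n$ and $k$.
\end{lem}

\begin{proof}
It suffices to show that for $r\ge3$ any unimodular column $b\in P^r$ can be taken to $e_r$ by a number of transvections bounded in terms of $r$ and $k$. Indeed, once the last column of a matrix in $\SL(r,P)$ is $e_r$, another $r-1$ row operations bring the matrix into $\SL(r-1,P)$. We use induction on $k$.

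For $i=1,\ldots,r-1$ in turn, add a multiple of $b_r$ to $b_i$ so that $b_i$ avoids those minimal primes over $\langle b_1,\ldots,b_{i-1}\rangle$ that do not contain $b_r$. This is possible by prime avoidance. A prime containing the new $b_1,\ldots,b_{r-1}$ cannot contain $b_r$, so its height is at least $r-1\ge2$.

If $k=0$, then $b_1,\ldots,b_{r-1}$ generate the unit ideal. So $r-1$ transvections make $b_r=1$, and $r-1$ more finish the reduction.

Let $k\ge1$. By Lemma~\ref{known}(e) we can write $P=B[y]$, with $B$ a polynomial ring over $\Z$ in $k-1$ variables, so that $\langle b_1,\ldots,b_{r-1}\rangle$ contains a monic polynomial $f$. Adding $y^qf$ to $b_r$ for a large $q$, we make $b_r$ monic by $r-1$ transvections.

Let $\Sigma$ be a finite non-empty set of primes of $B$, and let $B_\Sigma$ be the localisation at the complement of their union. The ring $B_\Sigma[y]/\langle b_r\rangle$ is finite over $B_\Sigma$, hence semilocal. So over $B_\Sigma[y]$ we can make $b_1$ invertible modulo $b_r$ by adding multiples of $b_2,\ldots,b_{r-1}$ to it. Then two transvections make $b_2=1$, and $r$ more produce $e_r$. This takes $2r$ transvections in all. Evaluating them at $y=0$ as well and collecting denominators, we get
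$$
b(y)\in E(r,B_s[y])^{\le4r}\,b(0)
$$
for some $s\in B$ outside all primes of $\Sigma$.

Choose $s_1$ in this way for $\Sigma=\{0\}$, and then $s_{i+1}$ for the set of minimal primes over $\langle s_1,\ldots,s_i\rangle$. The height of this ideal grows at each step and $\dim B=k$, so at most $k+1$ steps give the unit ideal. By Lemma~\ref{patch}, a bounded number of transvections takes $b(y)$ to $b(0)\in B^r$. The induction hypothesis applies to $b(0)$.
\end{proof}

The {\it companion matrix} of a monic polynomial $\chi\in R[T]$ of degree $n$ is the matrix of multiplication by $T$ on $R[T]/\langle\chi\rangle$ in the basis $1,T,\ldots,T^{n-1}$.

\begin{lem}\label{companion}
If $C\in\SL(n,R)$ is a companion matrix, then the sequence $(C^m)_{m\ge1}$ is bounded over $R$.
\end{lem}

\begin{proof}
By specialisation we may assume that
$$
R=P=\Z[c_1,\ldots,c_{n-1}],\qquad\chi=T^n+c_{n-1}T^{n-1}+\ldots+c_1T+(-1)^n.
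$$
Let $u=(C^m)_m\in\SL(n,\tilde P)$. We write $\equiv$ for equality modulo $E(n,\tilde P)$. This subgroup is normal in $\GL(n,\tilde P)$ and stable under transposition. By Lemma~\ref{reduce} we have $u\equiv h$ for some $h\in\SL(2,\tilde P)$. We compute $u^t$ in two ways.

First, $h^t=wh^{-1}w^{-1}$ for the elementary matrix $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Hence
$$
u^t\equiv h^t\equiv h^{-1}\equiv u^{-1}.
$$

Second, consider the bilinear form on $P[T]/\langle\chi\rangle$ that sends $(f_1,f_2)$ to the coordinate of $f_1f_2$ at $T^{n-1}$. Its Gram matrix $S$ has ones on the antidiagonal and zeros above it, so $\det S=\pm1$. Multiplication by $T$ is self-adjoint, so $C^t=SCS^{-1}$ and $u^t=SuS^{-1}$. By Lemma~\ref{known}(c) we have $S\equiv\diag(1,\ldots,1,\pm1)$. This diagonal matrix commutes with $h$, because $n\ge3$. Hence
$$
u^t\equiv h\equiv u.
$$

Together these give $u^2\equiv1$, that is, the even powers of $C$ form a bounded sequence. Since $C\in E(n,P)$, so do the odd powers.
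\end{proof}

\begin{lem}\label{family}
For any $g\in E(n,B)$ there is $\gamma\in\SL(n,B[y])$ such that $\gamma(0)=g$ and the polynomial $\det(e_1,\gamma e_1,\ldots,\gamma^{n-1}e_1)$ is monic.
\end{lem}

\begin{proof}
Let $p_j$ be the coordinate projection of the $j$-th exterior power onto the basis vector $e_1\wedge\ldots\wedge e_j$. Call $W\in\SL(n,B[y])$ {\it dominant} if, for $j=1,\ldots,n-1$, the matrix polynomial $\wedge^jW$ has leading coefficient $p_j$.

Let $M$ be the upper unitriangular matrix with entries $M_{ab}=\binom{b-1}{a-1}y^{b-a}$ for $a\le b$. Its minor on the rows $a_1,\ldots,a_j$ and the columns $b_1,\ldots,b_j$ is an integer multiple of $y^{\sum b_i-\sum a_i}$. The exponent is maximal only for the first $j$ rows and the last $j$ columns. For this minor the integer is the Vandermonde determinant of $j$ consecutive integers divided by $0!\,1!\cdots(j-1)!$, which equals $1$. It follows that $D=MM^t$ is dominant. Also $D(0)=1$.

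Let $c\in E(n,\Z)$ be the signed permutation matrix with $ce_i=e_{i+1}$ for $i<n$. Write $c^{-1}g=\tau_1\cdots\tau_N$ with transvections $\tau_\nu$ over $B$, and put
$$
W=D\tau_1D\tau_2\cdots D\tau_ND,\qquad\gamma=cW.
$$
Then $\gamma(0)=g$. The principal minors of a transvection equal $1$, so $p_j(\wedge^j\tau_\nu)p_j=p_j$. Therefore $W$ is dominant.

Put $\omega_j=e_1\wedge\gamma e_1\wedge\ldots\wedge\gamma^{j-1}e_1$. Then
$$
\omega_1=e_1,\qquad\omega_{j+1}=e_1\wedge(\wedge^jc)(\wedge^jW)\,\omega_j.
$$
By induction, the leading coefficient of $\omega_j$ is $e_1\wedge\ldots\wedge e_j$. For $j=n$ this is the assertion.
\end{proof}

\subsection*{Proof of Proposition \ref{cyclic}}

Let $A=B[y]$, and take $\gamma$ from Lemma~\ref{family}. Let $Q$ be the matrix with columns $e_1,\gamma e_1,\ldots,\gamma^{n-1}e_1$, so that $s=\det Q$ is monic. Let $C\in\SL(n,A)$ be the companion matrix of the characteristic polynomial of $\gamma$. The Cayley--Hamilton theorem gives $\gamma Q=QC$. Hence
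$$
(\gamma^m)_m=Q\,(C^m)_m\,Q^{-1}\qquad\text{in }\GL\bigl(n,(\tilde A)_s\bigr).
$$
By Lemma~\ref{companion} we have $(C^m)_m\in E(n,\tilde A)$. So $(\gamma^m)_m$ is elementary over $(\tilde A)_s$ by Lemma~\ref{known}(a), and then over $\tilde A$ by Lemma~\ref{monic}. In other words, $(\gamma^m)_m$ is bounded over $B[y]$. Setting $y=0$ completes the proof. \qed

\section{Finding the level of an almost representation}\label{levelsection}

It remains to prove Proposition~\ref{level}. Fix $i\ne j$ and choose a third index $k$. Let $U$ be the group generated by all $t_{ik}(a)$ and $t_{kj}(b)$ with $a,b\in J$. The commutators
$$
[t_{ik}(a),t_{kj}(b)]=t_{ij}(ab)
$$
are central in $U$, so $U$ is nilpotent and hence amenable. By Lemma~\ref{kazhdan}, the restriction of $\mu$ to $U$ is within $2\eps$ of a representation $\pi_{ij}\colon U\to U(d)$.

Let $\rho$ be an irreducible summand of $\pi_{ij}$, of dimension $q$. By Schur's lemma $\rho(t_{ij}(ab))$ is a scalar. It is a commutator, so its determinant is $1$ and its $q$-th power is trivial. Hence $\rho(t_{ik}(qa))$ commutes with all generators of $\rho(U)$, and it is a scalar too.

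Thus the conjugations by the matrices $\rho(t_{ik}(a))$, $a\in J$, form an abelian complex linear group of finite exponent. Such a group is diagonalisable and therefore finite. So the elements $a$ for which $\rho(t_{ik}(a))$ is a scalar form an additive subgroup of finite index in $J$. For these $a$ we have $\rho(t_{ij}(ab))=1$ for all $b\in J$.

Let $F$ be the intersection of these subgroups over all pairs $i\ne j$ and all summands in a decomposition of $\pi_{ij}$ into irreducibles. It has finite index in $J$, and so does the ideal $J_0$ of $R$ generated by $F$. Every element $c\in J_0^2$ is a sum of products $ab$ with $a\in F$ and $b\in J$. Hence $\pi_{ij}(t_{ij}(c))=1$ and $\ell(t_{ij}(c))\le2\eps$. This proves Proposition~\ref{level}. \qed

\begin{rem}
This is the only part of the argument where finite dimensionality is essential. The index of $J_0$ depends on $d$, but it does not enter the estimates of Section~\ref{reduction}.
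\end{rem}

\end{document}
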